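\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Loc}{\mathcal{L}}
\newcommand{\TO}{\mathrm{Top}/\mathrm{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ocap}{cap}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Ex}{Example}
\newtheorem*{ThmA}{Theorem \ref{isotopy}}
\newtheorem*{ThmB}{Theorem \ref{class}}
\newtheorem*{ThmC}{Theorem \ref{localglobal}}

\title{\bf Expanding maps on smooth manifolds: existence and deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

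\begin{document}

\begin{abstract}
We show that a smooth self-cover of a closed manifold of dimension different from four is isotopic to an expanding map as soon as it has the homotopy type of one. This determines the closed smooth manifolds of these dimensions which carry an expanding map: they are the aspherical ones whose fundamental group is virtually nilpotent with a positively graded Lie algebra, whatever their smooth structure. In every dimension, we also prove that the homotopy groups of the space of self-covers relative to the space of expanding maps are direct sums of local terms, one for each periodic orbit. It follows that in dimension at most three, homotopic expanding maps are joined by a path of expanding maps. In high dimensions, a single isotopy class can contain infinitely many expanding maps which cannot be joined in this way, even up to smooth conjugacy.
\end{abstract}

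\maketitle

Let $N$ be a closed connected smooth manifold of dimension $n$. By a self-cover of $N$ we mean a smooth local diffeomorphism $f:N\to N$. It is called expanding if, for some Riemannian metric, there are $c>0$ and $\mu>1$ with
\begin{equation}\label{exp}
|Df^r(v)|\geq c\mu^r|v| \quad\text{for all tangent vectors } v \text{ and all } r\geq0.
\end{equation}
The choice of metric is irrelevant, and a suitable one gives $c=1$. We write $\Cov(N)$ for the space of self-covers with the $C^\infty$ topology and $\Exp(N)$ for the open subset of expanding maps. Two self-covers are isotopic if they lie in the same component of $\Cov(N)$.

\smallskip

Topologically, expanding maps are well understood. By work of Shub, Franks and Gromov \cite{shub,franks,gromov}, each of them is topologically conjugate to an expanding affine endomorphism of an infra-nilmanifold $\Gamma\backslash G$. Building on \cite{dd}, Der\'e \cite[Theorem 3.1]{dere} showed that $\Gamma\backslash G$ has such an endomorphism exactly when the Lie algebra of $G$ has a positive grading; see also the independent work of Cornulier \cite{corn}.

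These results do not say whether a given smooth manifold carries an expanding map, because an infra-nilmanifold of dimension at least $5$ usually has many smooth structures. Farrell and Jones \cite{fj} constructed expanding maps on connected sums of a torus with an exotic sphere. Farrell and Gogolev \cite{fg} found, in each dimension at least $7$, a torus with an exotic PL structure that carries one. In this paper we solve the general problem in all dimensions except four, and we do so in each isotopy class separately.

\smallskip

Call $f\in\Cov(N)$ \emph{homotopically expanding} if there are a homotopy equivalence $s$ from $N$ to an infra-nilmanifold and an expanding affine endomorphism $\varphi$ with $sf\simeq\varphi s$. By the generalized Bieberbach theorems \cite{dekimpe}, this says that $N$ is aspherical, that $\pi_1(N)$ is virtually nilpotent, and that $f$ induces an expanding automorphism of the associated real Lie algebra. The first section contains the facts from smoothing theory which we need, and the second section proves our main result:

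\begin{ThmA}
A self-cover of a closed manifold of dimension $n\neq4$ is isotopic to an expanding map if and only if it is homotopically expanding.
\end{ThmA}

\noindent No iterate is taken, and the eigenvalues may be arbitrarily close to the unit circle. In the third section we combine this with the results of \cite{dere} on gradings:

\begin{ThmB}
For a closed connected smooth manifold $N$ of dimension $n\neq4$, the following are equivalent:
\begin{enumerate}[$(1)$]
\item $N$ admits an expanding map;
\item $N$ is homeomorphic to an infra-nilmanifold $\Gamma\backslash G$ for which the Lie algebra of $G$ has a positive grading;
\item $N$ is aspherical, and $\pi_1(N)$ is virtually nilpotent with a positively graded real Lie algebra.
\end{enumerate}
\end{ThmB}

The fourth section describes how far the expanding map in an isotopy class is from being unique. To a periodic orbit $x$ of an expanding map we attach a space $\Loc_x$, consisting of the compactly supported isotopies of the local model at $x$ after which all backward orbits still converge to one repelling orbit.

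\begin{ThmC}
Let $f$ be an expanding map of a closed manifold $N$ of any dimension. For all $j\geq0$,
$$\pi_{j+1}\big(\Cov(N),\Exp(N),f\big)\cong\bigoplus_x\pi_j(\Loc_x),$$
where $x$ runs over the periodic orbits of $f$.
\end{ThmC}

\noindent For $j=0$ the direct sum is the pointed set of finitely supported families. In the last section we deduce that for $n\leq3$ the expanding maps in a homotopy class form a connected space. For $n\geq7$, on the other hand, the doubling map of the torus is isotopic to infinitely many expanding maps which are pairwise inequivalent under deformation and smooth conjugacy. We do not compute the local terms in general, and the existence problem in dimension four remains open.

\smallskip

The proofs rest on one observation. Lifting an isotopy through a high iterate of an expanding map makes it very short, while its derivatives stay bounded in the lifted metric. It can then be cut off along a set which every orbit visits rarely, and a bounded loss at rare times does not destroy expansion. Rarely visited sets, and their construction by general position, come from Shub and Weiss \cite{sw} and Lindenstrauss \cite{lind}. Killing smoothing obstructions in finite covers is a classical device for tori \cite{ks}, and Proposition \ref{virtual}(a) is due to Davis \cite[Appendix]{fks}. Theorem \ref{localglobal} is reminiscent of the localization of pseudoisotopies at closed geodesics by Farrell and Jones \cite{fj2}.

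\section{Isotopies under finite covers}

A \emph{field} will be a smooth time-dependent vector field $X=(X_t)_{t\in[0,1]}$. We write $\Phi_t(X)$ for the isotopy it generates and put $\Phi(X)=\Phi_1(X)$. By Gronwall's inequality, a bound on the covariant derivative of $X$ gives bounds on the derivatives of $\Phi(X)$ and its inverse.

We use the following results about a closed smooth manifold $Q$ of dimension $n\geq5$.
\begin{enumerate}
\item[(S1)] The smooth structures on the topological manifold $Q$, up to concordance or equivalently up to isotopy, correspond bijectively to $[Q,\TO]$. The given structure corresponds to the trivial class \cite[Essays I and IV]{ks}.
\item[(S2)] There is a bijection of pointed sets $\pi_1(\Homeo(Q),\Diff(Q))\cong[Q,\Omega(\TO)]$. This is parametrized smoothing theory, together with the fact that $\mathrm{Top}(n)/\mathrm O(n)\to\TO$ is $(n+2)$-connected; see \cite[Essay V]{ks} and \cite{bl}.
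\item[(S3)] The space $\TO$ is $2$-connected and has finite homotopy groups \cite{km,ks}.
\end{enumerate}
The bijections in (S1) and (S2) are natural for finite coverings.

For the rest of this section, $M=\Gamma\backslash G$ is an infra-nilmanifold of dimension $n\geq5$ with an expanding affine endomorphism $\varphi$, induced by $\alpha\in\Aff(G)$ with $\alpha\Gamma\alpha^{-1}\subseteq\Gamma$. We fix a $\Gamma$-invariant metric $g_1$ on $G$ and $\lambda>1$ such that $|D\alpha(v)|\geq\lambda|v|$ for all $v$. A map or a field on $G$ is \emph{periodic} if it commutes with a finite index subgroup of $\Gamma$. Periodic maps are at bounded distance from the identity.

\begin{Lem}\label{kill}
A map from an infra-nilmanifold to a simply connected CW complex with finite homotopy groups is null-homotopic on some finite cover.
\end{Lem}

\begin{proof}
Virtually polycyclic groups are good in the sense of Serre \cite[I.2.6]{serre}. So a cohomology class of positive degree with finite coefficients on an infra-nilmanifold vanishes on a finite cover. If the map lifts to the $(i-1)$-connected cover of the target, the obstruction to lifting it to the $i$-connected cover is such a class. After finitely many steps the map lifts to a space whose connectivity exceeds the dimension.
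\end{proof}

\begin{Prop}\label{virtual}
\leavevmode
\begin{enumerate}[\rm(a)]
\item For every smooth structure $\Sigma$ on $M$ there is a periodic homeomorphism of $G$ which is a diffeomorphism from the standard structure to the lift of $\Sigma$.
\item Every periodic diffeomorphism of $G$ equals $\Phi(X)$ for a periodic field $X$.
\end{enumerate}
\end{Prop}

\begin{proof}
(a) By (S1), (S3) and Lemma \ref{kill}, the identity of some finite cover of $M$ is isotopic to a diffeomorphism from the standard structure to the lift of $\Sigma$. Lift this isotopy to $G$.

(b) Let $u$ commute with a subgroup $\Lambda$ of index $d$ in $\Gamma$. Then $u_k=\alpha^{-k}u\alpha^k$ commutes with $\{\gamma\in\Gamma\mid\alpha^k\gamma\alpha^{-k}\in\Lambda\}$, which has index at most $d$. So all $u_k$ commute with the intersection $\Lambda_0$ of the finitely many subgroups of index at most $d$. As $\alpha^{-1}$ is a contraction, $u_k$ converges uniformly to the identity.

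The group $\Homeo(\Lambda_0\backslash G)$ is locally contractible \cite{ek}. For large $k$, we therefore find a topological isotopy from the identity to the map induced by $u_k$, so small that its lift to $G$ ends at $u_k$. By (S2), (S3) and Lemma \ref{kill}, its lift to some finite cover $\Lambda_1\backslash G$ is homotopic, with fixed ends, to a smooth isotopy. Hence $u_k$ is smoothly isotopic to the identity through maps commuting with $\Lambda_1$. Conjugating by $\alpha^k$ gives an isotopy for $u$ which commutes with $\alpha^k\Lambda_1\alpha^{-k}$, and this subgroup has finite index in $\Gamma$.
\end{proof}

\section{Self-covers isotopic to expanding maps}

We start by constructing rarely visited sets. Orbits are forward orbits unless stated otherwise. A $\delta$-pseudo-orbit of $f$ is a sequence $(y_j)$ with $d(f(y_j),y_{j+1})<\delta$.

\begin{Lem}\label{generic}
Let $f$ be a smooth self-map of a closed $n$-manifold $Q$. Every smooth function $\psi_0:Q\to\R$ is a uniform limit of smooth functions $\psi$ such that no orbit of $f$ contains $n+2$ distinct points on the same level set of $\psi$.
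\end{Lem}

\begin{proof}
Embed $Q$ in a Euclidean space and let $V$ be the space of polynomials of degree at most $n+1$. These take arbitrary values at any $n+2$ distinct points. Fix $i_0<\dots<i_{n+1}$, and let $O$ be the open set of $y\in Q$ for which the points $f^{i_j}(y)$ are distinct. The map
$$O\times(\psi_0+V)\to\R^{n+1},\qquad (y,\psi)\mapsto\big(\psi(f^{i_j}y)-\psi(f^{i_0}y)\big)_{1\leq j\leq n+1}$$
is a submersion. Its zero set has dimension $\dim V-1$, so it projects to a null set in $\psi_0+V$. Any $\psi$ outside these countably many null sets will do.
\end{proof}

\begin{Lem}\label{cells}
Let $\varphi$ be an expanding map of $M$. There are a closed set $Z_0\subseteq M$ and an integer $b_0$ such that every orbit visits $Z_0$ at most $b_0$ times and every component of $M\setminus Z_0$ lies in an embedded ball.
\end{Lem}

\begin{proof}
Approximate finitely many bump functions by functions $\psi_i$ as in Lemma \ref{generic}, in such a way that the sets $\{\psi_i>s_i\}$ cover $M$ and lie in embedded balls for all $s_i$ near $1/2$. There are only countably many periodic points, so we can choose $s_i$ such that $\psi_i^{-1}(s_i)$ contains none. A point visited twice by an orbit is periodic. Hence each orbit visits $\psi_i^{-1}(s_i)$ at most $n+1$ times. Take $Z_0=\bigcup_i\psi_i^{-1}(s_i)$.
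\end{proof}

\begin{Thm}\label{isotopy}
A self-cover of a closed manifold of dimension $n\neq4$ is isotopic to an expanding map if and only if it is homotopically expanding.
\end{Thm}

\begin{proof}
The condition is necessary by \cite{gromov}. Conversely, let $f\in\Cov(N)$ and let $s:N\to M=\Gamma\backslash G$ be a homotopy equivalence with $sf\simeq\varphi s$.

If $n\leq3$, we can take $s$ to be a diffeomorphism, by the classification of surfaces, geometrization and the Bieberbach theorems. Identify $N$ with $M$. Lifting the homotopy gives $f=\varphi u$ with $u$ a diffeomorphism homotopic to the identity. Such a $u$ is isotopic to the identity \cite{epstein,wald,scott,bo}, so $f$ is isotopic to $\varphi$.

Now let $n\geq5$. By Farrell and Hsiang \cite{fh} we can take $s$ to be a homeomorphism. So $N$ is $M$ with another smooth structure, and $f\simeq\varphi$. We use $\alpha$, $g_1$ and $\lambda$ as in Section 1.

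\smallskip
\noindent\textbf{Step 1: the universal cover.}
Let $w$ be the periodic homeomorphism of Proposition \ref{virtual}(a). Then $\rho(\gamma)=w^{-1}\gamma w$ defines an action of $\Gamma$ on $G$ which is smooth for the standard structure, and $w$ identifies $\rho(\Gamma)\backslash G$ with $N$. On a normal subgroup $\Lambda$ of finite index we have $\rho(\gamma)=\gamma$. The map $f$ lifts to a diffeomorphism $\tilde f$ of $G$ with
$$\tilde f\rho(\gamma)\tilde f^{-1}=\rho(\alpha\gamma\alpha^{-1}),$$
and $w\tilde f$ is at bounded distance from $\alpha w$. Fix a $\rho(\Gamma)$-invariant metric $g_0$ on $G$. Both $g_0$ and $g_1$ are $\Lambda$-invariant, so they agree up to a bounded factor.

For $\gamma\in\Gamma$ define a diffeomorphism $u_\gamma$ of $G$ by
\begin{equation}\label{ugamma}
\rho(\gamma)\tilde f u_\gamma=\gamma\alpha .
\end{equation}
The map $\rho(\gamma)^{-1}\gamma$ depends only on the coset $\Lambda\gamma$, and it commutes with $\Lambda$. So there are only finitely many $u_\gamma$, and they commute with the finite index subgroup $\Lambda\cap\alpha^{-1}\Lambda\alpha$. By Proposition \ref{virtual}(b) we have $u_\gamma=\Phi(X_\gamma)$, where $X_\gamma$ runs through a finite set of periodic fields. These fields and their covariant derivatives are bounded for $g_0$.

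\smallskip
\noindent\textbf{Step 2: large copies of $N$.}
Put $\Gamma_k=\alpha^k\Gamma\alpha^{-k}$ and give $N_k=\rho(\Gamma_k)\backslash G$ the metric $g_0$. The map $\tilde f$ induces a self-cover $f_k$ of $N_k$, and $\tilde f^k$ induces a diffeomorphism $N\to N_k$ conjugating $f$ to $f_k$. It thus suffices to show that some $f_k$ is isotopic to an expanding map.

The map $\alpha^{-k}w$ induces a homeomorphism $q_k:N_k\to M$. By Step 1 there is a constant $C$, independent of $k$, with
\begin{equation}\label{qk}
d(q_ky,q_ky')\leq C\lambda^{-k}\big(1+d(y,y')\big),\qquad d(q_kf_ky,\varphi q_ky)\leq C\lambda^{-k}.
\end{equation}
Take $Z_0$ as in Lemma \ref{cells}. The covering $G\to N_k$ has a smooth section $\sigma$ over the open set $O=q_k^{-1}(M\setminus Z_0)$. Define a norm $\|\cdot\|$ on $TN_k$ by using $\sigma^*g_1$ over $O$ and $g_0$ elsewhere. It is discontinuous, but it agrees with $g_0$ up to a factor independent of $k$. For $y\in O\cap f_k^{-1}(O)$ there is a unique $\gamma(y)\in\Gamma_k$ with
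\begin{equation}\label{section}
\sigma(f_ky)=\rho(\gamma(y))\tilde f\sigma(y),
\end{equation}
and $\gamma(y)$ is locally constant.

\smallskip
\noindent\textbf{Step 3: the isotopy.}
Every orbit of $\varphi$ visits $Z=Z_0\cup\varphi^{-1}(Z_0)$ at most $b=2b_0$ times. Put $e(y)=d(q_ky,Z)$ and let $\delta>0$. If $k$ is large in terms of $\delta$, then \eqref{qk} shows that $\{e\geq\delta\}\subseteq O\cap f_k^{-1}(O)$ and that the sets $\{e\leq\delta\}$ and $\{e\geq2\delta\}$ are at distance greater than $2$. Choose a smooth function $\tau:N_k\to[0,1]$ with $|d\tau|\leq1$ which is $0$ on the first of these two sets and $1$ on the second. Put
$$X(y)=\tau(y)\,\big(\sigma^*X_{\gamma(y)}\big)(y),\qquad h=f_k\circ\Phi(X),$$
where $X$ is extended by zero. Then $h$ is a self-cover isotopic to $f_k$.

The field $X$ and its covariant derivative are bounded independently of $\delta$ and $k$. The same is true of the inverse of $Df_k$, since $f_k$ covers $f$. So there is $c\in(0,1)$, independent of $\delta$ and $k$, with
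\begin{equation}\label{always}
\|Dh(v)\|\geq c\|v\|\quad\text{for all } v.
\end{equation}
The flow lines of $X$ have bounded length. For large $k$, the estimates \eqref{qk} therefore have two consequences. First, $q_k$ maps orbits of $h$ to $\delta$-pseudo-orbits of $\varphi$. Second, a flow line starting at a point $y$ with $e(y)>3\delta$ stays in $\{e>2\delta\}$. Along this flow line $\tau=1$ and $\gamma=\gamma(y)$ is constant, so $\sigma(\Phi(X)y)=u_\gamma\sigma(y)$. By \eqref{ugamma} and \eqref{section} we get $\sigma h=\gamma\alpha\sigma$ near $y$. As $\gamma$ is an isometry of $g_1$,
\begin{equation}\label{mostly}
\|Dh(v)\|\geq\lambda\|v\|\quad\text{for } v\in T_yN_k \text{ with } e(y)>3\delta.
\end{equation}

\smallskip
\noindent\textbf{Step 4: the constants.}
Choose $m>b$ with $c^b\lambda^{m-b}\geq2$. Next choose $\delta$ such that every $\delta$-pseudo-orbit of $\varphi$ of length $m$ has at most $b$ terms within distance $3\delta$ of $Z$. This is possible, since otherwise a limit for $\delta\to0$ would be an orbit visiting $Z$ more than $b$ times. Finally take $k$ large enough for Step 3. Then \eqref{always} and \eqref{mostly} give $\|Dh^m(v)\|\geq2\|v\|$ for all $v$. Since $\|\cdot\|$ is comparable to a Riemannian metric, $h$ is expanding.
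\end{proof}

\section{Applications to exotic infra-nilmanifolds}

Theorem \ref{isotopy} reduces the existence of an expanding map in a given homotopy class to an equation in a finite set.

\begin{Thm}\label{realize}
Let $\varphi$ be an expanding affine endomorphism of an infra-nilmanifold $M$ of dimension $n\geq5$, and let $\Sigma$ be a smooth structure on $M$ with class $\theta\in[M,\TO]$. Then $M_\Sigma$ has an expanding map homotopic to $\varphi$ if and only if $\varphi^*\theta=\theta$.
\end{Thm}

\begin{proof}
If $\varphi^*\theta=\theta$, then (S1) gives a diffeomorphism $u:M_\Sigma\to M_{\varphi^*\Sigma}$ which is topologically isotopic to the identity. So $\varphi u$ is a self-cover of $M_\Sigma$, and Theorem \ref{isotopy} applies to it.

Conversely, a self-cover of $M_\Sigma$ homotopic to $\varphi$ has the form $\varphi u$, where $u:M_\Sigma\to M_{\varphi^*\Sigma}$ is a diffeomorphism homotopic to the identity. The manifold $M\times[0,1]$ is topologically rigid relative to its boundary \cite{fh}, so $u$ is topologically pseudo-isotopic to the identity. Hence $\Sigma$ and $\varphi^*\Sigma$ are concordant.
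\end{proof}

\begin{Ex}
Let $S$ be a homotopy $n$-sphere of order $d$. The class of $T^n\#S$ is pulled back from $S^n$ by a map of degree one. So every expanding integer matrix $A$ with $\det A\equiv1 \pmod d$ is induced by an expanding map of $T^n\#S$.
\end{Ex}

To solve the equation $\varphi^*\theta=\theta$ we use a variant of the construction in \cite{dd}.

\begin{Lem}\label{degree}
Suppose that the Lie algebra of $G$ has a positive grading, and let $d\geq1$. Then $\Gamma\backslash G$ has an expanding affine endomorphism of degree prime to $d$.
\end{Lem}

\begin{proof}
After a conjugation we can assume that $\Gamma\subseteq G_\Q\rtimes\Delta$, where $G_\Q$ is the rational Mal'cev completion of $\Gamma\cap G$ and $\Delta$ is a finite group of automorphisms of $G_\Q$, see \cite{dd}. By \cite[Theorems 1.2 and 2.2]{dere}, the Lie algebra of $G_\Q$ has a positive grading preserved by $\Delta$. Let $\alpha_t$ be the automorphism which multiplies the part of degree $i$ by $t^i$. It commutes with $\Delta$, so for $\gamma=(y,a)\in\Gamma$ we have
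$$\alpha_t\gamma\alpha_t^{-1}=\big(\alpha_t(y)y^{-1}\big)\gamma.$$
The coordinates of $\alpha_t(y)y^{-1}$ in a Mal'cev basis of $\Gamma\cap G$ are rational polynomials in $t$ which vanish at $t=1$. So there is $d'\geq1$ such that, for $\gamma$ in a finite generating set, they are integers whenever $t\equiv1\pmod{d'}$. For $t=1+dd'$ the map $\alpha_t$ induces an expanding endomorphism whose degree is a power of $t$.
\end{proof}

\begin{Thm}\label{class}
For a closed connected smooth manifold $N$ of dimension $n\neq4$, the following are equivalent:
\begin{enumerate}[$(1)$]
\item $N$ admits an expanding map;
\item $N$ is homeomorphic to an infra-nilmanifold $\Gamma\backslash G$ for which the Lie algebra of $G$ has a positive grading;
\item $N$ is aspherical, and $\pi_1(N)$ is virtually nilpotent with a positively graded real Lie algebra.
\end{enumerate}
\end{Thm}

\begin{proof}
That (1) implies (2) follows from \cite{gromov} and \cite[Theorem 3.1]{dere}, and (2) clearly implies (3). Assume (3). The group $\pi_1(N)$ is torsion-free, so $N$ is homotopy equivalent to an infra-nilmanifold $M$ as in (2). For $n\leq3$ it is diffeomorphic to $M$, and (1) follows from Lemma \ref{degree}. For $n\geq5$ it is diffeomorphic to some $M_\Sigma$ by \cite{fh}.

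Let $d$ be the product of the orders of the groups $A_i=\pi_i(\TO)$ with $i\leq n+1$, and take $\varphi$ as in Lemma \ref{degree}. By the transfer, $\varphi^*$ is injective on the finite groups $H^*(M;A_i)$, and hence bijective. By obstruction theory, $\varphi^*$ then permutes the finite set $[M,\TO]$. Some iterate of $\varphi$ therefore fixes the class of $\Sigma$, and Theorem \ref{realize} gives (1).
\end{proof}

\begin{Cor}
Among closed smooth manifolds of dimension $n\neq4$, the existence of an expanding map depends only on the homotopy type.
\end{Cor}

\section{Deformations of expanding maps}

In this section $f$ is an expanding map of a closed manifold $N$ of any dimension $n$. Fix a metric $g$ and $\lambda>1$ with $|Df(v)|\geq\lambda|v|$. The same inequality holds for each of the metrics $g_k=(f^k)^*g$. We abbreviate $(f^k)^*$ to $f^{k*}$.

Every smooth path of self-covers starting at $f$ equals $f\Phi_t(X)$ for a unique field $X$. So if $\E$ denotes the set of fields $X$ for which $f\Phi(X)$ is expanding, then
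$$\pi_{j+1}(\Cov(N),\Exp(N),f)=\pi_j(\E),$$
with the zero field as base point.

\smallskip
\noindent\textbf{The local spaces.}
Let $P$ be a finite union of periodic orbits. Let $\pi:W_P\to N$ be the disjoint union of the universal covers of $N$ based at the points of $P$, with the metric $\pi^*g$. Write $|w|$ for the distance from $w\in W_P$ to the base point of its component. The map $f$ lifts to a diffeomorphism $F$ of $W_P$ which permutes the base points, and $|Fw|\geq\lambda|w|$. We identify a small neighborhood of the base points with a neighborhood of $P$.

A diffeomorphism is called a \emph{source} if it has a finite invariant set of repelling periodic points, one in each component, which attracts every backward orbit. Here repelling means that all eigenvalues of the return map have absolute value greater than $1$. Let $\Loc_P$ be the set of compactly supported fields $Y$ on $W_P$ for which $F\Phi(Y)$ is a source. It is the product of the sets $\Loc_x$ over the orbits $x\subseteq P$.

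A \emph{family} will be a smooth family of fields indexed by $S^j$ which is zero at the base point. Families and homotopies in $\Loc_P$ are required to have a common compact support, and $\pi_j(\Loc_P)$ is understood in this sense.

Let $X$ be a family in $\E$, and let $a>0$ bound the length of its vectors. Choose a compactly supported smooth function $\chi:W_P\to[0,1]$ with
\begin{equation}\label{cutoff}
\chi(w)=1\quad\text{for } |w|\leq 2a\lambda/(\lambda-1).
\end{equation}
The map $H=F\Phi(\chi\pi^*X)$ satisfies $|H^{-1}w|\leq|w|/\lambda+a$. So every backward orbit enters the region in \eqref{cutoff} and stays there. On that region $H^{-1}$ is the inverse of a lift of the expanding map $f\Phi(X)$, and such a lift is a source by the contraction principle. Hence $\chi\pi^*X$ is a family in $\Loc_P$. The admissible functions $\chi$ form a convex set, so we obtain a map
$$o_P:\pi_j(\E)\to\pi_j(\Loc_P),\qquad [X]\mapsto[\chi\pi^*X],$$
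which is a homomorphism for $j\geq1$.

\begin{Thm}\label{localglobal}
For all $j\geq0$, the maps $o_x$ give an isomorphism
$$\pi_{j+1}\big(\Cov(N),\Exp(N),f\big)\cong\bigoplus_x\pi_j(\Loc_x),$$
where $x$ runs over the periodic orbits of $f$.
\end{Thm}

We need four lemmas. The first two provide the inverse map.

\begin{Lem}\label{pull}
Every family $X$ in $\E$ is homotopic in $\E$ to $f^*X$. Every family $Y$ in $\Loc_P$ is homotopic in $\Loc_P$ to $F^*Y$.
\end{Lem}

\begin{proof}
Put $u_t=\Phi_t(X)$ and $\tilde u_t=\Phi_t(f^*X)$, so that $f\tilde u_t=u_tf$. The isotopies $t\mapsto\tilde u_{st}u_tu_{st}^{-1}$, for $s\in[0,1]$, lead from $(u_t)$ to $(\tilde u_t)$. They lie in $\E$, because $f\tilde u_su_1u_s^{-1}=u_s(fu_1)u_s^{-1}$ is conjugate to $fu_1$. The same formula works for $Y$.
\end{proof}

If $Y$ is a compactly supported field on $W_P$ and $k$ is large, then $F^{k*}Y$ is supported close to the base points. We write $\iota_kY$ for the corresponding field on $N$.

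\begin{Lem}\label{plant}
Given $P$, $c>0$ and $\mu>1$, there is a neighborhood $U$ of $P$ with the following property. If $F\Phi(Y)$ satisfies \eqref{exp} with the constants $c,\mu$, and if $F^{k*}Y$ is supported in $U$, then $\iota_kY\in\E$.
\end{Lem}

\begin{proof}
We may assume $c\leq1$. Let $U$ be a small metric neighborhood of $P$ and put $h=f\Phi(\iota_kY)$. Then $h=f$ outside $U$, and $h(U)=f(U)$. Near $P$, the map $f$ multiplies the distance to $P$ by a factor between $\lambda$ and a fixed constant. So an orbit of $h$ which leaves $U$ stays outside for at least $T$ steps, where $T\to\infty$ as $U$ shrinks. Choose $U$ with $c\lambda^{T/2}\geq1$.

We measure with $g_k$. On $U$, the map $F^k$ is an isometry from $g_k$ to $\pi^*g$ which conjugates $h$ to $F\Phi(Y)$. So a stay of $r$ steps in $U$ expands by at least $c\mu^r$, while each step outside $U$ expands by at least $\lambda$. In an orbit segment, every stay except the last is followed by at least $T$ steps outside $U$. Hence $|Dh^r(v)|\geq c\min(\mu,\sqrt\lambda)^r|v|$.
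\end{proof}

The sources $H=F\Phi(Y)$ in a family or a homotopy in $\Loc_P$ satisfy \eqref{exp} with common constants. Indeed, take a neighborhood $O$ of the repelling points with $H^{-1}(\overline O)\subseteq O$, on which $H$ expands some metric. There is $T$ such that $H^{-T}$ maps the common support into $O$. An orbit then lies in $O$ for an initial interval of time, and after $T$ further steps it only meets points where $H=F$. These choices remain valid for nearby parameters, and the parameter space is compact.

So $\iota_kY$ is a family in $\E$ for all large $k$. As $\iota_{k+1}Y=\iota_kF^*Y$, Lemma \ref{pull} shows that its class is independent of $k$ for large $k$. This defines a map
$$\iota:\bigoplus_x\pi_j(\Loc_x)\to\pi_j(\E).$$

\smallskip
\noindent\textbf{Slow functions.}
The orbit capacity of a closed set $Z\subseteq N$ is
$$\ocap(Z)=\lim_{l\to\infty}\frac1l\max_{y\in N}\#\{0\leq r<l\mid f^r(y)\in Z\}.$$
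It is subadditive, and $\ocap(f^{-1}Z)\leq\ocap(Z)$. If $\ocap(Z)<\varepsilon$, then by compactness there are $l$ and $\delta>0$ such that every $\delta$-pseudo-orbit of length $l$ has fewer than $\varepsilon l$ terms within distance $\delta$ of $Z$. In particular, some closed neighborhood of $Z$ has capacity less than $\varepsilon$.

We say that $Z$ \emph{controls} a smooth function $\tau:N\to[0,1]$ if $\tau(fy)=\tau(y)\in\{0,1\}$ for all $y\notin Z$. A smooth path of such functions is \emph{$\varepsilon$-slow} if there are finitely many closed sets of capacity less than $\varepsilon$ such that each function of the path is controlled by one of them.

\begin{Lem}\label{hybrid}
For every family $X$ in $\E$ there is $\varepsilon>0$ such that, for every $\varepsilon$-slow path $(\tau_s)$ and all sufficiently large $k$, the fields $\tau_s\,f^{k*}X$ lie in $\E$.
\end{Lem}

\begin{proof}
Put $h=f\Phi(\tau_s f^{k*}X)$ and measure vectors with $g_k$. The local isometry $f^k:(N,g_k)\to(N,g)$ semiconjugates $f\Phi(f^{k*}X)$ to $f\Phi(X)$. So $f$ and all maps $f\Phi(f^{k*}X)$ satisfy \eqref{exp} with constants $c\leq1$ and $\mu$ which depend only on the family. For large $k$ we have $|d\tau_s|\leq1$. After decreasing $c$, still independently of the path and of $k$, we thus also have $|Dh(v)|\geq c|v|$. Choose $\varepsilon$ with $c^{2\varepsilon}\mu^{1-\varepsilon}>1$.

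Let $Z$ be one of the finitely many controlling sets, with $l$ and $\delta$ as above, and suppose that it controls $\tau_s$. Distances will refer to $g$. For large $k$, the flow lines of $\tau_sf^{k*}X$ are shorter than $\delta/2$, and orbits of $h$ are $\delta$-pseudo-orbits of $f$. If $d(y,Z)>\delta$, then $\tau_s$ takes a single value, $0$ or $1$, on the ball $B(y,\delta)$ and on its image under $f$. This image contains $B(fy,\delta)$, and hence $h(y)$. So along a run of consecutive points at distance greater than $\delta$ from $Z$, the map $h$ agrees locally with one and the same of the maps $f$ and $f\Phi(f^{k*}X)$.

An orbit segment whose length $r$ is a multiple of $l$ has at most $\varepsilon r$ points within distance $\delta$ of $Z$, and at most $\varepsilon r+1$ maximal runs. It therefore expands by at least $c\,(c^{2\varepsilon}\mu^{1-\varepsilon})^r$.
\end{proof}

There is no slow path from $1$ to $0$, as one sees at a fixed point. The next lemma says that short periodic orbits are the only obstacle.

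\begin{Lem}\label{slow}
For every $\varepsilon>0$ there are $P$ and a compactly supported smooth function $\chi_0:W_P\to[0,1]$, equal to $1$ near the base points, such that for all large $i$ the functions $1$ and $\chi_0\circ F^i$ on $N$ are joined by an $\varepsilon$-slow path.
\end{Lem}

\begin{proof}
Take an integer $m>5/\varepsilon$, and let $P$ be the finite set of points of period at most $2(n+1)m^2$. For $\beta:N\to[0,1]$ put
$$\hat\beta=1-\prod_{r=0}^{m-1}(1-\beta\circ f^r).$$
Call a pair $(A_0,A_1)$ of disjoint closed sets \emph{thick} if the closure $S$ of $N\setminus(A_0\cup A_1)$ has capacity less than $1/m^2$. Say that $\beta$ fits the pair if $\beta=0$ on $A_0$ and $\beta=1$ on $A_1$. In that case $\hat\beta$ is controlled by
$$Z=\bigcup_{r=0}^mf^{-r}S\ \cup\ \Big(A_1\cap\bigcap_{r=1}^{m}f^{-r}A_0\Big)\ \cup\ \Big(f^{-m}A_1\cap\bigcap_{r=0}^{m-1}f^{-r}A_0\Big).$$
An orbit visits each of the two sets in parentheses at most once in $m$ consecutive steps. So $\ocap(Z)\leq(m+1)/m^2+2/m\leq4/m$.

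Fix a compactly supported smooth $\beta_0:W_P\to[0,1]$ which equals $1$ near the base points, and regard $\beta_*=\beta_0\circ F^i$ as a function on $N$. Every orbit of $F$ meets the closure of $\{0<\beta_0<1\}$ at most $d$ times, for some $d$. Given $l$, if $i$ is large, then an orbit of $f$ starting in the support of $\beta_*$ stays near $P$ for $l$ steps. The closure of $\{0<\beta_*<1\}$ then has capacity at most $d/l$. Hence $(\beta_*^{-1}(0),\beta_*^{-1}(1))$ is thick for large $i$.

Choose $\psi$ as in Lemma \ref{generic} with $|\psi-(1-\beta_*)|<1/4$. For $s\in[1/2,2]$, the level set $\psi^{-1}(s)$ misses $P$. An orbit contains at most $n+1$ distinct points of it, and each of these recurs, if at all, with period greater than $2(n+1)m^2$. So $\ocap(\psi^{-1}(s))<1/m^2$. By compactness, there are $\eta\in(0,1/4)$ and finitely many closed intervals $I$ with $\ocap(\psi^{-1}I)<1/m^2$ such that each $[s-\eta,s+\eta]$ lies in one of them. Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-\eta]$ and to $0$ on $[\eta,\infty)$.

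As $s$ goes from $2$ to $1/2$, the functions $\zeta(\psi-s)$ lead from $1$ to a function which fits $(\beta_*^{-1}(0),\beta_*^{-1}(1))$. Continue linearly to $\beta_*$. Each function on this path fits one of finitely many thick pairs. Applying $\beta\mapsto\hat\beta$ gives an $\varepsilon$-slow path from $1$ to $\hat\beta_*$.

Finally put $\chi_0=1-\prod_{r=0}^{m-1}(1-\beta_0\circ F^r)$. For large $i$, the functions $\hat\beta_*$ and $\chi_0\circ F^i$ differ only on an arbitrarily small closed neighborhood $V$ of $f^{-m}(P)\setminus P$. This finite set contains no periodic point, so we can assume $\ocap(V)<1/(2m)$. The linear path between the two functions is controlled by $Z\cup V\cup f^{-1}V$, where $Z$ is the set controlling $\hat\beta_*$. Its capacity is less than $5/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localglobal}]
We show that $(o_x)_x\circ\iota$ is the identity and that $\iota$ is surjective.

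Let $Y$ be a family in $\Loc_P$ and let $x$ be any periodic orbit. As $k\to\infty$, the length of $\iota_kY$ tends to $0$ and its support shrinks to $P$. By \eqref{cutoff}, we may therefore compute $o_x[\iota_kY]$ with a fixed function $\chi$ supported close to the base points of $W_x$. For large $k$, the field $\chi\pi^*\iota_kY$ equals $F^{k*}Y_x$ if $x\subseteq P$, and it vanishes otherwise. The first claim now follows from Lemma \ref{pull}.

Let $X$ be a family in $\E$, with vectors of length at most $a$. Take $\varepsilon$ from Lemma \ref{hybrid}, and then $P$ and $\chi_0$ from Lemma \ref{slow}. Put $\chi_l=\chi_0\circ F^{-l}$ for integers $l$, and interpolate linearly for real $l$. We claim that there is $l_0$ such that the maps $H_l=F\Phi(\chi_l\pi^*X)$ with $l\geq l_0$ satisfy \eqref{exp} with common constants.

The derivatives $d\chi_l$ are uniformly bounded for $l\geq0$, so single steps of $H_l$ contract by at most a fixed factor. Choose $0<R_1<R_2$ such that $\chi_0$ and $\chi_1$ equal $1$ for $|w|\leq2R_1$ and $0$ for $|w|\geq R_2/2$. For an orbit $(w_r)$ of $H_l$, the numbers $t_r=|F^{-\lfloor l\rfloor}w_r|$ satisfy
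$$t_{r+1}\geq\lambda\big(t_r-a\lambda^{-\lfloor l\rfloor}\big).$$
For large $l$ this is at least $\sqrt\lambda\,t_r$ whenever $t_r\geq R_1$. So the orbit splits into three consecutive parts, each possibly empty. In the first, $t_r<R_1$ and $H_l$ agrees locally with the lift of $f\Phi(X)$. The second has bounded length. In the third, $t_r>R_2$ and $H_l=F$ locally. This proves the claim. We also take $l_0$ so large that $\chi_{l_0}$ satisfies \eqref{cutoff}.

Let $U$ be given by Lemma \ref{plant} for these constants. Fix $i$ so large that Lemma \ref{slow} applies and that $\chi_0\circ F^{i'}$ is supported in $U$ for all $i'\geq i$. For all large $k$ we then have homotopies in $\E$
$$X\ \simeq\ f^{k*}X\ \simeq\ (\chi_0\circ F^i)\,f^{k*}X\ =\ \iota_k(\chi_{k-i}\pi^*X)\ \simeq\ \iota_k(\chi_{l_0}\pi^*X).$$
The first comes from Lemma \ref{pull}, and the second from Lemmas \ref{hybrid} and \ref{slow}. The last lets $l$ decrease from $k-i$ to $l_0$, and it stays in $\E$ by Lemma \ref{plant}. Hence $[X]=\iota(o_P[X])$.
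\end{proof}

\section{Low dimensions and a new type of example}

We now study $\pi_0(\Loc_x)$ by means of orbit spaces, a standard tool for Morse--Smale diffeomorphisms, see for example \cite{bgmp}. If $H$ is the germ of a diffeomorphism of $\R^n$ at a repelling fixed point, then the quotient $E_H$ of a punctured neighborhood by $H$ is a closed manifold. For a smooth path $(H_t)$ of such germs, the $E_{H_t}$ form a smooth bundle over $[0,1]$. This gives a diffeomorphism $E_{H_0}\to E_{H_1}$, well defined up to isotopy, which we call \emph{transport}. By translation and rescaling, any compact family of repelling germs can be deformed to a family of linear maps, and then into $2\cdot\mathrm O(n)$.

\begin{Lem}\label{germ}
Let $H$ be a source of $\R^n$ fixing $0$, and let $(H_t)$ be a smooth path of repelling germs at $0$ starting at the germ of $H$. Then $H$ is the start of a path of sources with the germs $H_t$ which agree with $H$ outside a fixed compact set.
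\end{Lem}

\begin{proof}
A trivialization of the bundle $(E_{H_t})$ lifts to an isotopy $c_t$ of a punctured neighborhood of $0$, starting at the identity, with $c_tH=H_tc_t$. Take a small closed ball $B$ around $0$ which lies in the interior of $H(B)$. Extend $c_t$ from a neighborhood of the closure of $H(B)\setminus H^{-1}(B)$ to an isotopy $\bar c_t$ with compact support in $\R^n\setminus\{0\}$. Use $H_t$ on $\bar c_t(B)$ and $\bar c_tH\bar c_t^{-1}$ outside $\bar c_t(H^{-1}B)$. The two maps agree on the overlap and together define a source.
\end{proof}

\begin{Thm}\label{low}
On a closed manifold of dimension at most $3$, any two homotopic expanding maps are joined by a path of expanding maps.
\end{Thm}

\begin{proof}
For $n=1$ we interpolate linearly between lifts, so let $n$ be $2$ or $3$. As in the proof of Theorem \ref{isotopy}, the two maps are isotopic. By Theorem \ref{localglobal} it remains to show that each $\Loc_x$ is connected.

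The components of $W_x$ are copies of $\R^n$, and the group $\Diff_c(\R^n)$ of compactly supported diffeomorphisms is contractible \cite{smale,hatcher}. So it suffices to prove that the sources which agree with $F$ outside a compact set form a connected space. If $x$ has period $p$, such a source is freely determined by its restrictions to the first $p-1$ components and by its return map on the first. The restrictions can be deformed to those of $F$, so we may assume $p=1$.

Let $A=\mathrm{diag}(\pm1,1,\dots,1)$, with the sign given by the action of $F$ on the orientation, and put $D=2A$. After moving the fixed point to $0$, Lemma \ref{germ} deforms each of our sources to a source $H$ which equals $D$ near $0$. Then $H=aDa^{-1}$ for the diffeomorphism $a=\lim_{r}H^rD^{-r}$, which is the identity near $0$. Conjugating the whole space by one such diffeomorphism, we can assume $F=D$.

Now $a$ commutes with $D$ near infinity, so it agrees there with a diffeomorphism $w$ of $\R^n\setminus\{0\}$ commuting with $D$. The manifold $E_D$ is a torus, a Klein bottle or an $S^2$-bundle over $S^1$. Each of its diffeomorphisms which preserves the class of the projection to $S^1$ is isotopic to an orthogonal bundle automorphism \cite{lick,gluck,kr}. Hence $w$ is isotopic, through maps commuting with $D$, to a map $y\mapsto R(|y|)y$ with $R(r)\in\mathrm{SO}(n)$.

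Cut off this isotopy near $0$ and use that $\Diff_c(\R^n)$ is connected. This gives a path $a_t$ of diffeomorphisms, commuting with $D$ near infinity, from $a$ to a map $y\mapsto R'(|y|)y$ with $R'(r)\in\mathrm{SO}(n)$ constant for small $r$. The sources $a_tDa_t^{-1}$ lead from $H$ to a map $y\mapsto2B(|y|)y$, where $B(r)\in\mathrm O(n)$ is constant for small $r$ and equals $A$ for large $r$. Finally, the sources $y\mapsto2B\big(\sqrt{|y|^2+s}\big)y$ reach $D$ as $s$ increases.
\end{proof}

Farrell and Gogolev \cite{fg2} found infinitely many components in spaces of Anosov diffeomorphisms by conjugating with exotic diffeomorphisms of the torus. The following expanding maps remain distinct after any smooth conjugation.

\begin{Thm}\label{example}
For $n\geq7$, the doubling map $f$ of $T^n$ is isotopic to infinitely many expanding maps, none of which is joined in $\Exp(T^n)$ to a smooth conjugate of another.
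\end{Thm}

\begin{proof}
Let $x=\{0\}$, so that $W_x=\R^n$, $F(y)=2y$ and $E=E_F=S^1\times S^{n-1}$. Let $K$ be the finite subgroup of $\pi_0\Homeo(E)$ formed by the orthogonal bundle automorphisms.

\smallskip
\noindent\textbf{An invariant.}
Let $H$ be either a source which equals $F$ outside a compact set, or a lift of an expanding map homotopic to $f$. Then $h_H=\lim_rF^{-r}H^r$ is a homeomorphism conjugating $H$ to $F$; in the second case this is Shub's conjugacy \cite{shub}. The convergence is uniform, at a rate depending only on $\sup|H-F|$. Compose the transport $E\to E_H$ along a path of germs with the map $E_H\to E$ induced by $h_H$. Loops of germs can be deformed into $2\cdot\mathrm{SO}(n)$, so transport around a loop lies in $K$. We obtain a double coset
$$\kappa(H)\in K\backslash\pi_0\Homeo(E)/K,$$
which is constant along paths in $\Loc_x$ and in $\Exp(T^n)$.

If $H$ is replaced by $cHc^{-1}$, with $c$ a lift of a diffeomorphism of $T^n$, then $h_H$ is replaced by $Ah_Hc^{-1}$ for some $A\in\GL(n,\Z)$. Both $A$ and the germ of $c$ can be deformed to orthogonal maps. So $\kappa$ is invariant under smooth conjugacy. It is also independent of the lift, since all lifts are conjugate by integer translations.

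For $X\in\E$, the maps $F\Phi(\pi^*X)$ and $F\Phi(\chi\pi^*X)$ have the same germ at their fixed point. As the region $\{\chi=1\}$ exhausts $\R^n$, the conjugacy of the second converges to that of the first, uniformly on compact sets. By local contractibility of $\Homeo(E)$, the two maps have the same invariant. By Theorem \ref{localglobal}, it thus suffices to show that $\kappa$ takes infinitely many values on $\Loc_x$.

\smallskip
\noindent\textbf{Its values.}
The group $\pi_0\Diff(S^1\times D^{n-1}\text{ rel }\partial)$ is abelian and not finitely generated, by Hatcher and Wagoner \cite{hw}. The kernel of its map to $\pi_0\Diff(E)$ is a quotient of the fundamental group of the space of framed embedded circles in $E$, which is finitely generated by general position. So $\pi_0\Diff(E)$ is infinite. By (S2) and (S3), it maps to $\pi_0\Homeo(E)$ with finite kernel. Hence the orientation preserving diffeomorphisms $w$ of $\R^n\setminus\{0\}$ which commute with $F$ give infinitely many classes $[w]\in\pi_0\Homeo(E)$.

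Gluing a neighborhood of $\infty\in S^n$ to $\R^n$ by $w$ gives a homotopy sphere, and there are only finitely many of these \cite{km}. By the disc theorem, the $w$ which agree near infinity with a diffeomorphism $a$ of $\R^n$ that is the identity near $0$ therefore form a subgroup of finite index. For such a $w$, the source $H=aFa^{-1}$ equals $F$ near $0$ and near infinity. Moreover $h_H=wa^{-1}$, so $\kappa(H)=K[w]K$.

Write $H=Fu$ with $u\in\Diff_c(\R^n)$. Choose $u'$ supported in a small ball close to $0$ which embeds in $E$, such that $uu'$ is isotopic to the identity in $\Diff_c(\R^n)$. Then $Hu'$ is a source of the form $F\Phi(Y)$ with $Y\in\Loc_x$. Passing from $H$ to $Hu'$ changes the induced homeomorphism of $E$ by one supported in a ball, and this is isotopic to the identity by the Alexander trick. So $\kappa(Hu')=K[w]K$, and infinitely many double cosets occur.
\end{proof}

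\begin{thebibliography}{99}

\bibitem{bo} M. Boileau and J.-P. Otal, Scindements de Heegaard et groupe des hom\'eotopies des petites vari\'et\'es de Seifert, \emph{Invent. Math.} 106 (1991).

\bibitem{bgmp} C. Bonatti, V. Grines, V. Medvedev and O. Pochinka, Bifurcations of Morse--Smale diffeomorphisms with wildly embedded separatrices, \emph{Proc. Steklov Inst. Math.} 256 (2007).

\bibitem{bl} D. Burghelea and R. Lashof, The homotopy type of the space of diffeomorphisms I, \emph{Trans. Amer. Math. Soc.} 196 (1974).

\bibitem{corn} Y. Cornulier, Gradings on Lie algebras, systolic growth, and cohopfian properties of nilpotent groups, \emph{Bull. Soc. Math. France} 144 (2016).

\bibitem{dekimpe} K. Dekimpe, \emph{Almost-Bieberbach groups: affine and polynomial structures}, Lecture Notes in Math. 1639, Springer, 1996.

\bibitem{dd} K. Dekimpe and J. Der\'e, Expanding maps and non-trivial self-covers on infra-nilmanifolds, \emph{Topol. Methods Nonlinear Anal.} 47 (2016), arXiv:1407.8106.

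\bibitem{dere} J. Der\'e, Gradings on Lie algebras with applications to infra-nilmanifolds, \emph{Groups Geom. Dyn.} 11 (2017). Theorem numbers refer to the 2014 arXiv version.

\bibitem{ek} R. D. Edwards and R. C. Kirby, Deformations of spaces of imbeddings, \emph{Ann. of Math.} 93 (1971).

\bibitem{epstein} D. B. A. Epstein, Curves on 2-manifolds and isotopies, \emph{Acta Math.} 115 (1966).

\bibitem{fg} F. T. Farrell and A. Gogolev, Examples of expanding endomorphisms on fake tori, \emph{J. Topol.} 7 (2014), arXiv:1307.3223.

\bibitem{fg2} F. T. Farrell and A. Gogolev, The space of Anosov diffeomorphisms, \emph{J. Lond. Math. Soc.} 89 (2014).

\bibitem{fh} F. T. Farrell and W. C. Hsiang, Topological characterization of flat and almost flat Riemannian manifolds $M^n$ $(n\neq3,4)$, \emph{Amer. J. Math.} 105 (1983).

\bibitem{fj} F. T. Farrell and L. E. Jones, Examples of expanding endomorphisms on exotic tori, \emph{Invent. Math.} 45 (1978).

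\bibitem{fj2} F. T. Farrell and L. E. Jones, $K$-theory and dynamics I, \emph{Ann. of Math.} 124 (1986).

\bibitem{fks} D. Fisher, B. Kalinin and R. Spatzier, Global rigidity of higher rank Anosov actions on tori and nilmanifolds, with an appendix by J. F. Davis, \emph{J. Amer. Math. Soc.} 26 (2013).

\bibitem{franks} J. Franks, Anosov diffeomorphisms, in \emph{Global Analysis}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970.

\bibitem{gluck} H. Gluck, The embedding of two-spheres in the four-sphere, \emph{Trans. Amer. Math. Soc.} 104 (1962).

\bibitem{gromov} M. Gromov, Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} 53 (1981).

\bibitem{hatcher} A. Hatcher, A proof of the Smale conjecture, $\Diff(S^3)\simeq\mathrm O(4)$, \emph{Ann. of Math.} 117 (1983).

\bibitem{hw} A. Hatcher and J. Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque 6, 1973.

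\bibitem{km} M. Kervaire and J. Milnor, Groups of homotopy spheres I, \emph{Ann. of Math.} 77 (1963).

\bibitem{kr} M. H. Kim and F. Raymond, The diffeotopy group of the twisted 2-sphere bundle over the circle, \emph{Trans. Amer. Math. Soc.} 322 (1990).

\bibitem{ks} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton, 1977.

\bibitem{lick} W. B. R. Lickorish, Homeomorphisms of non-orientable two-manifolds, \emph{Proc. Cambridge Philos. Soc.} 59 (1963).

\bibitem{lind} E. Lindenstrauss, Lowering topological entropy, \emph{J. Anal. Math.} 67 (1995).

\bibitem{scott} P. Scott, Homotopy implies isotopy for some Seifert fibre spaces, \emph{Topology} 24 (1985).

\bibitem{serre} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem{shub} M. Shub, Endomorphisms of compact differentiable manifolds, \emph{Amer. J. Math.} 91 (1969).

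\bibitem{sw} M. Shub and B. Weiss, Can one always lower topological entropy?, \emph{Ergodic Theory Dynam. Systems} 11 (1991).

\bibitem{smale} S. Smale, Diffeomorphisms of the 2-sphere, \emph{Proc. Amer. Math. Soc.} 10 (1959).

\bibitem{wald} F. Waldhausen, On irreducible 3-manifolds which are sufficiently large, \emph{Ann. of Math.} 87 (1968).

\end{thebibliography}

\end{document}
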